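# Kolmogorov widths and entropy of invariant sets of smooth mappings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a compact subset of a Banach space, invariant under a $C^\infty$ mapping whose derivative is contracting modulo compact operators. We show that the thickness exponent of $A$, which measures the decay of its Kolmogorov widths, is at most the topological entropy divided by the essential contraction rate. This bound is attained. When the derivative is compact, the widths therefore decay faster than any power. Together with a second criterion, this confirms the zero thickness conjecture of Ott, Hunt and Kaloshin for smoothing and asymptotically smoothing equations with a $C^\infty$ solution map, including the two-dimensional Navier–Stokes equations with rough forcing. The same method extends the entropy theorems of Yomdin, Newhouse and Buzzi to infinite dimension. In particular, the Navier–Stokes attractor carries a measure of maximal entropy.

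## 1. Introduction

Throughout, $X$ is a real Banach space with closed unit ball $B$. The Kolmogorov widths and the thickness exponent of a bounded set $K\subset X$ are
$$
d_n(K)_X:=\inf_{\dim V\le n}\ \sup_{x\in K}\ \operatorname{dist}(x,V),\qquad
\tau(K):=\inf\{1/s:\ s>0,\ d_n(K)_X=O(n^{-s})\}.
$$
Cohen and DeVore [5] proved that a holomorphic mapping preserves algebraic decay of the widths, up to a loss in the exponent. Li and Zhang [10] made that loss arbitrarily small. We study what happens when the mapping is iterated and the set is invariant.

For a bounded operator $T$, let $\chi(T)$ be the infimum of the $\theta$ such that $T(B)$ is covered by finitely many balls of radius $\theta$. This quantity is submultiplicative, and it vanishes exactly when $T$ is compact. Our standing assumption is the following.

**(H)** The set $A\subset X$ is compact, $S$ is a $C^\infty$ mapping from an open neighborhood of $A$ into $X$ with $S(A)=A$, and
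$$
\gamma^*:=-\lim_{p\to\infty}\frac1p\log\sup_{x\in A}\chi(DS^p(x))\in(0,\infty].
$$

Let $h$ be the topological entropy of $S$ on $A$. Our first result is

**Theorem 1.** *Under (H), $h$ is finite and*
$$
\tau(A)\le h/\gamma^*. \tag{1.1}
$$
*In particular, if $DS(x)$ is compact for every $x\in A$, then $d_n(A)_X=O(n^{-s})$ for every $s>0$.*

For $x\in A$, let $B_n(x,\varrho)$ be the set of $y\in X$ such that $S^iy$ is defined and $\|S^iy-S^ix\|\le\varrho$ for $0\le i\le n$. For $Z\subset A$, let $M(Z,N,\delta)$ be the least number of classes in a partition of $Z$ such that the orbits of two points in the same class are $\delta$-close at times $0,\dots,N$. Following Bowen [2], set
$$
h^*(\varrho):=\sup_{x\in A}\ \lim_{\delta\to0}\ \limsup_{N\to\infty}\frac1N\log M\Big(A\cap\bigcap_{n\ge0}B_n(x,\varrho),N,\delta\Big).
$$

**Theorem 2.** *Under (H), $h^*(\varrho)\to0$ as $\varrho\to0$. Consequently, the entropy $\mu\mapsto h_\mu(S)$ is upper semicontinuous on the invariant probability measures on $A$. There is a measure of maximal entropy, and every continuous potential has an equilibrium state.*

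Both theorems are deduced in §2 from one approximation result, which is proved in §3. The method comes from [5]: localize the set, parametrize each piece by a box, approximate the composed mapping by polynomials, and take the span of their coefficients. For an iterate $S^n$, a direct localization produces exponentially many pieces, at too high a rate. We control this rate with Yomdin's reparametrizations [22, 8]. These require parameter spaces of bounded dimension, whereas the polynomial step raises the dimension. The two are reconciled by cutting the time interval into a number of stages that does not depend on $n$.

The motivation comes from attractors of dissipative PDEs. Hunt and Kaloshin [9] introduced the thickness exponent to quantify how faithfully a set can be mapped linearly into a finite-dimensional space. Ott, Hunt and Kaloshin [16] showed that typical such mappings preserve Hausdorff dimension when $\tau=0$ and the target has large enough dimension. They conjectured that many attractors of the equations of mathematical physics have $\tau=0$.

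This is known for attractors that are bounded in all Sobolev spaces [7], which for the Navier–Stokes equations requires smooth forcing. For forcing in $L^2$, Pinto de Moura and Robinson [18] gave a partial answer. They proved the vanishing of the Lipschitz deviation, a smaller exponent in which linear spaces are replaced by Lipschitz graphs. The conjecture does not specify a class of equations. Theorem 1 proves it whenever the time-one map is $C^\infty$ with compact derivative, and Theorem 7 extends it to equations that are only asymptotically smoothing. Neither uses spatial regularity of all orders.

In finite dimension, Theorem 2 is due to Yomdin [22], Newhouse [15] and Buzzi [4], and it fails for finite smoothness [13]. It cannot be transferred by embedding, since attractors of smooth parabolic equations need not lie in any finite-dimensional Lipschitz manifold [6]. The ergodic theory of mappings satisfying conditions like (H) includes Lyapunov exponents, horseshoes and the entropy formula [1, 11, 21]. We know of no earlier version of Theorem 2 in this setting. Applications to PDEs are given in §4.

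## 2. The proofs of Theorems 1 and 2

Since $A$ is compact, each derivative of $S$ is bounded on some neighborhood of $A$. Fix $\Lambda\ge2$ and $0<\varrho_0\le1$ such that $S$ is defined and $\|DS\|,\|D^2S\|\le\Lambda$ on $A+\varrho_0B$.

Suppose that $2\varrho\le\varrho_0$, $y\in B_k(x,\varrho)$ and $\Lambda^k\|y-v\|\le\varrho$. Induction on $i$ shows that $v\in B_k(x,2\varrho)$ and that, for $0\le i\le k$,
$$
\|S^iy-S^iv\|\le\Lambda^i\|y-v\|,\qquad
\|S^iy-S^iv-DS^i(v)(y-v)\|\le\Lambda^{2i}\|y-v\|^2. \tag{2.1}
$$

We say that a set has an *$(N,m,\varepsilon)$-library* if it is contained in a union of at most $N$ sets $V+\varepsilon B$, where each $V$ is a linear space of dimension at most $m$. This is the kind of approximation measured by Temlyakov's nonlinear widths [20]. The main work lies in the next theorem.

**Theorem 3.** *Assume (H). Then $h<\infty$. For any $0<\gamma<\gamma^*$ and $\eta>0$, there exist $m$, $\varrho>0$ and $C$ such that, for all $x\in A$ and $n\ge1$, the set $S^n(A\cap B_n(x,\varrho))$ has a $(Ce^{\eta n},m,Ce^{-\gamma n})$-library.*

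We also need a Banach space form of Yomdin's reparametrization lemma. Let $Q:=(0,1)^m$, where $\mathbb R^m$ carries the maximum norm.

**Lemma 4.** *Let $m\ge1$, $\beta>0$ and $0<\varrho_1\le\varrho_0$, and let $r\ge2m\beta^{-1}\log\Lambda$ be an integer. There exist $\varrho>0$ and $C$ with the following property. For any $x\in A$, $k\ge0$ and linear space $V$ of dimension at most $m$, the set $V\cap B_k(x,\varrho)$ is covered by the images of at most $Ce^{\beta k}$ maps $\phi\in C^r(Q,X)$ satisfying*
$$
\phi(Q)\subset B_k(x,\varrho_1),\qquad \|D^j(S^i\circ\phi)\|\le C,\quad 0\le i\le k,\ 1\le j\le r. \tag{2.2}
$$

Both statements remain true when $\varrho$ is decreased. We prove them in §3, after deriving the main theorems.

**Proof of Theorem 1 from Theorem 3.** Fix $0<\gamma<\gamma^*$ and $\eta>0$, and take $m$ and $\varrho$ from Theorem 3. By the definition of topological entropy, $A$ is covered by at most $Ce^{(h+\eta)n}$ sets $B_n(x,\varrho)$ with $x\in A$.

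Apply Theorem 3 to each of these sets and take the sum of all the spaces in all the libraries. Since $A=S^n(A)$, this gives a space of dimension at most $Cme^{(h+2\eta)n}$ that approximates $A$ within $Ce^{-\gamma n}$. Hence $\tau(A)\le(h+2\eta)/\gamma$. Letting $\eta\to0$ and $\gamma\to\gamma^*$ gives (1.1). If the derivatives are compact, then $\gamma^*=\infty$. $\square$

**Proof of Theorem 2 from Theorem 3 and Lemma 4.** Fix $0<\gamma<\gamma^*$ and put $\kappa:=\min\{1,\gamma/(2\log\Lambda)\}$. Given $\eta>0$, take $m$ from Theorem 3. Choose $\varrho\le\varrho_0/2$ so small that Theorem 3 holds with radius $\varrho$, and Lemma 4 holds with $\beta=\eta$ and radius $2\varrho$.

Let $x\in A$, $Z:=A\cap\bigcap_nB_n(x,\varrho)$ and $\delta>0$. For large $n$, put $k:=\lfloor\kappa n\rfloor$. The set $S^n(Z)$ has a $(Ce^{\eta n},m,\varepsilon)$-library with $\varepsilon=Ce^{-\gamma n}$, and
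$$
\Lambda^k\varepsilon\le Ce^{-\gamma n/2}\le\min\{\delta,\varrho\}.
$$
By (2.1), each point of $S^n(Z)$ stays $\delta$-close for $k$ steps to the orbit of some $v\in V\cap B_k(S^nx,2\varrho)$, with $V$ in this library.

Cover each set $V\cap B_k(S^nx,2\varrho)$ by the maps of Lemma 4. By (2.2), $Q$ can be cut into a number of pieces, independent of $n$, on which all the maps $S^i\circ\phi$ oscillate by at most $\delta$. Thus $Z$ splits into at most $C_\delta e^{2\eta n}$ classes, within which orbits are $3\delta$-close at times $n,\dots,n+k$.

Take $n_0$ large and define $n_{j+1}:=n_j+\lfloor\kappa n_j\rfloor$, so that $n_{j+1}\ge(1+\kappa/2)n_j$. There are $O(\log N)$ terms $n_j\le N$, and their sum is at most $3N/\kappa$. The times up to $n_0$ require only finitely many classes, by compactness. Intersecting all these partitions gives
$$
\log M(Z,N,3\delta)\le6\eta N/\kappa+O(\log N).
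$$
Hence $h^*(\varrho)\le6\eta/\kappa$. Since $\kappa$ does not depend on $\eta$, the first assertion follows.

A continuous map of a compact metric space with $h^*(\varrho)\to0$ is called asymptotically $h$-expansive. Misiurewicz [14] proved that such a map has an upper semicontinuous entropy function. The remaining assertions follow from the variational principle and the compactness of the set of invariant probability measures. $\square$

**Remark 5.** Theorem 1 is optimal. Let $X=\mathbb R\times\ell_2(\mathcal W)$, where $\mathcal W$ is the set of finite binary words. Given a nonincreasing sequence $\theta_k\in(0,1)$, set $U_\sigma e_w:=\theta_{|w|+1}e_{\sigma w}$ for $\sigma\in\{0,1\}$, and
$$
S(t,y):=(3t-2\sigma,\ e_\emptyset+U_\sigma y),
$$
where $\sigma=0$ for $t<1/2$ and $\sigma=1$ for $t>1/2$. Let $A$ be the product of the middle-thirds Cantor set with the set of vectors
$$
\sum_{k\ge0}\theta_1\cdots\theta_k\,e_{w_1\dots w_k},\qquad w\in\{0,1\}^{\mathbb N}.
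$$
On $A$, the map $S$ is conjugate to the two-sided full shift, so $h=\log2$. Projecting $A$ onto the words of length $k$ gives $2^k$ orthogonal vectors of norm $\theta_1\cdots\theta_k$. Therefore
$$
d_{2^{k-1}}(A)_X\ge\theta_1\cdots\theta_k/\sqrt2 .
$$
If $\theta_k=\theta$ for all $k$, then $\gamma^*=\log(1/\theta)$ and (1.1) is an equality. If $\theta_k\to0$ slowly, the derivatives are compact. So no prescribed rate faster than all powers can be guaranteed in the second assertion.

## 3. Proof of Theorem 3

Fix $0<\gamma<\gamma^*$. Constants denoted by $C$ never depend on $x$, $n$, $k$, $\varepsilon$ or $V$. Constants denoted by $c$ depend only on $m$ and $r$.

**Step 1: estimates for the derivative**

Choose $p$ such that
$$
\sup_{x\in A}\chi(DS^p(x))<\theta:=e^{-\gamma p}/4.
$$
By compactness of $A$ and continuity of $DS^p$, there exist $M\ge2$ and $0<\varrho_*\le\varrho_0$ such that $DS^p(y)B$ is covered by $M$ balls of radius $\theta$ for every $y\in A+\varrho_*B$. We draw two consequences.

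The first is Mañé's dimension bound [12]. Let $a\in A$ and let $\varepsilon$ be small. By Taylor's formula, $S^p(A\cap(a+\varepsilon B))$ is covered by $M$ balls of radius $\varepsilon/4$. It is therefore covered by $M$ balls of radius $\varepsilon/2$ centered in $A$. Since $S^p(A)=A$, iteration gives, with $d:=\log_2M$,
$$
A\text{ is covered by at most }C\varepsilon^{-d}\text{ balls of radius }\varepsilon\text{ centered in }A,\qquad0<\varepsilon\le1. \tag{3.1}
$$
Together with (2.1), this yields $h\le d\log\Lambda<\infty$.

The second consequence is that there is an $m_0$ with the following property. For all $x\in A$, $k\ge0$ and $y\in B_k(x,\varrho_*)$,
$$
DS^k(y)B\subset W+Ce^{-\gamma k}B\quad\text{for some space }W\text{ with }\dim W\le m_0. \tag{3.2}
$$

To prove this we use volume distortion, as in [1]. Choose $m_0$ with $M\le2^{m_0}$. For an operator $T$ and a space $E$ of dimension $m_0$, put
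$$
J(T,E):=\frac{\operatorname{vol}T(B\cap E)}{\operatorname{vol}(B\cap TE)},
$$
where vol is any Lebesgue measure on $TE$. Put $J(T,E):=0$ if $T$ is not injective on $E$. This quantity is multiplicative under composition.

If $T(B)$ is covered by $M$ balls of radius $\theta$, then $T(B\cap E)$ is covered by $M$ balls of $TE$ of radius $2\theta$. In that case $J(T,E)\le M(2\theta)^{m_0}\le e^{-\gamma pm_0}$. For $T=DS^{jp}(y)$ with $jp\le k$, it follows that
$$
J(T,E)\le e^{-\gamma jpm_0}\quad\text{for every }E. \tag{3.3}
$$

Suppose that $d_{m_0-1}(T(B))_X>\delta>0$. We can then successively choose $x_1,\dots,x_{m_0}\in B$ so that each $Tx_i$ is at distance greater than $\delta$ from the span of its predecessors. Let $E$ be the span of the $x_i$, and use coordinates in the basis $(Tx_i)$ of $TE$.

The set $T(B\cap E)$ contains the cross-polytope, of volume $2^{m_0}/m_0!$. For points of $B\cap TE$ whose coordinates beyond the $i$-th are fixed, the $i$-th coordinate varies by at most $2/\delta$. By Fubini's theorem, $B\cap TE$ has volume at most $(2/\delta)^{m_0}$. Thus $J(T,E)\ge\delta^{m_0}/m_0!$, and (3.3) gives $\delta\le m_0e^{-\gamma jp}$.

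Take $j=\lfloor k/p\rfloor$. The remaining factors of $DS^k(y)$ have a product of norm at most $\Lambda^p$, which proves (3.2).

**Step 2: local parametrization**

We now prove Lemma 4 by Yomdin's argument, checking that the constants do not depend on the dimension of $X$. We use the Yomdin–Gromov algebraic lemma [8], of which complete proofs are given in [3, 17]:

*Let $\Sigma\subset[-1,1]^N$ be a set of dimension at most $m$, defined by at most $D$ polynomial equations and inequalities of degree at most $D$. Then $\Sigma$ is the union of the images of at most $C(N,D,r)$ maps of class $C^r$ from $Q$ to $\Sigma$, whose partial derivatives of order at most $r$ are bounded by $1$.*

Call a $C^r$ map on $Q$ *normalized* if its derivatives of orders $1,\dots,r$ have norm at most $1$. The image of such a map has diameter at most $1$.

*Claim. Let $\psi\in C^r(Q,X)$ satisfy $\|D^r\psi\|\le K$, where $K\ge1$. Then $\psi^{-1}(B)$ is covered by the images of at most $cK^{m/r}$ maps $\omega:Q\to Q$ with two properties:*

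* *$\psi\circ\omega$ is normalized and takes values in $2B$;*
* *$\xi\circ\omega$ is normalized whenever $\xi$ is.*

To prove the claim, cover $Q$ by at most $cK^{m/r}$ open subcubes of side $K^{-1/r}$ and rescale. This reduces the problem to $K=1$.

Let $P$ be the Taylor polynomial of $\psi$ of degree $r-1$ at the center of $Q$. The derivatives of $\psi-P$ of orders $0,\dots,r$ are bounded by $1$. The values of $P$ lie in a space of dimension $N\le c$. By Auerbach's lemma, this space has a basis in which the coordinates $P_i$ of $P$ satisfy
$$
\max_i|P_i|\le\|P\|\le\sum_i|P_i|.
$$
In particular, $|P_i|\le2$ on $\psi^{-1}(B)$. Apply the algebraic lemma to
$$
\Sigma:=\{(z,P_1(z)/2,\dots,P_N(z)/2):\ z\in Q,\ \max_i|P_i(z)|\le2\},
$$
and let $\omega$ denote the $z$-component of one of the resulting maps.

The derivatives of $\omega$ and $P\circ\omega$ of orders $1,\dots,r$ are bounded by $c$. By the chain rule, the same holds for $\psi\circ\omega=P\circ\omega+(\psi-P)\circ\omega$, and for $\xi\circ\omega$ with $\xi$ normalized. A further covering of $Q$ by at most $c$ small subcubes makes all these maps normalized. Finally, discard the $\omega$ for which the image of $\psi\circ\omega$ misses $B$. This proves the claim.

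Now fix a large integer $q$, and consider the rescaled maps
$$
G_l(u):=\varrho^{-1}\big(S^q(S^{lq}x+\varrho u)-S^{(l+1)q}x\big),\qquad u\in2B,\ l\ge0.
$$
Choose $\varrho$, depending on $q$ and $r$, so small that $2\varrho\Lambda^q\le\varrho_1$ and the derivatives of $S,\dots,S^q$ of order at most $r$ are bounded on $A+2\varrho B$. Then $\|DG_l\|\le\Lambda^q$. After decreasing $\varrho$, we also have $\|D^jG_l\|\le C\varrho^{j-1}\le1$ for $2\le j\le r$. Hence
$$
\|D^r(G_l\circ\psi)\|\le c\Lambda^q
$$
for every normalized $\psi$ with values in $2B$.

Again by Auerbach's lemma, $\varrho^{-1}(V-x)\cap B$ is covered by at most $c$ normalized affine maps with values in $2B$. Apply the claim successively to the images of these maps under $G_0,G_1,\dots$. After $l$ applications we have at most $c(c\Lambda^{qm/r})^l$ maps $\psi$, for each of which
$$
\psi,\quad G_0\circ\psi,\quad\dots,\quad G_{l-1}\circ\dots\circ G_0\circ\psi
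$$
are all normalized with values in $2B$. Their images cover the points of $\varrho^{-1}(V-x)\cap B$ whose first $l$ iterates remain in $B$.

Since $\Lambda^{m/r}\le e^{\beta/2}$, we can choose $q$ at the outset so that $c\Lambda^{qm/r}\le e^{\beta q}$. Take $l=\lfloor k/q\rfloor$ and $\phi:=x+\varrho\psi$. Then (2.2) holds at the multiples of $q$. It holds at the intermediate times by the chain rule and the choice of $\varrho$. This proves Lemma 4.

**Step 3: piecewise polynomial approximation**

The next lemma shows that $S^k$ improves the accuracy of a library. The price is a slowly growing number of spaces, whose dimension is larger but still bounded.

**Lemma 6.** *Given $m\ge1$ and $\beta,b>0$, there exist $m'$, $\varrho>0$ and $C\ge1$ with the following property. Let $x\in A$, $1\le k\le n$, $\dim V\le m$, and*
$$
e^{-bn}\le\varepsilon\le\varrho\,\Lambda^{-2k}e^{-\gamma k}. \tag{3.4}
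$$
*Then $S^k\big(B_k(x,\varrho)\cap(V+\varepsilon B)\big)$ has a $(Ce^{\beta n},m',C\varepsilon e^{-\gamma k})$-library.*

**Proof.** Choose an integer $r$ such that
$$
\frac{\beta r}{2m}\ge b+\gamma+2\log\Lambda+1. \tag{3.5}
$$
Choose $\varrho_1\le\varrho_*$ so that the derivatives of $S$ of order at most $r+1$ are bounded on $A+\varrho_1B$. By (3.5), Lemma 4 applies with $\beta/2$ in place of $\beta$. Take $\varrho\le\varrho_0/2$ so that its conclusion holds with radius $2\varrho$.

Let $y=v+u\in B_k(x,\varrho)$, with $v\in V$ and $\|u\|\le\varepsilon$. By (2.1) and (3.4), we have $v\in B_k(x,2\varrho)$ and
$$
\|S^ky-S^kv-DS^k(v)u\|\le\varepsilon e^{-\gamma k}. \tag{3.6}
$$
Thus $v=\phi(z)$ for one of at most $Ce^{\beta k/2}$ maps $\phi$ satisfying (2.2). For each such map, put
$$
F(z):=S^k(\phi(z)),\qquad T(z):=DS^k(\phi(z)).
$$

We have $\|D^rF\|\le C$. The operator $T(z)$ is the product of the $k$ factors $DS(S^i\phi(z))$. Each factor has norm at most $\Lambda$, and by (2.2) its derivatives up to order $r$ are bounded by $C$. Leibniz's rule writes $D^rT$ as a sum of $k^r$ products, each with at most $r$ differentiated factors. Therefore
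$$
\|D^rT\|\le Ck^r\Lambda^k.
$$

Cover $Q$ by at most $Ce^{\beta n/2}$ open subcubes of side $\lambda:=e^{-\beta n/(2m)}$. In each subcube, use tensor product Lagrange interpolation at a fixed interior grid, scaled to the subcube. It has $r^m$ nodes $z_\alpha$ and basis polynomials $\ell_\alpha$. This interpolation reproduces polynomials of total degree less than $r$, and $\sum_\alpha|\ell_\alpha|\le c$ on the subcube. Taylor's formula and (3.5) give
$$
\Big\|F(z)-\sum_\alpha\ell_\alpha(z)F(z_\alpha)\Big\|+\Big\|T(z)-\sum_\alpha\ell_\alpha(z)T(z_\alpha)\Big\|
\le Cn^r\Lambda^n\lambda^r\le Ce^{-(b+\gamma)n}\le C\varepsilon e^{-\gamma k}. \tag{3.7}
$$

Since $\phi(z_\alpha)\in B_k(x,\varrho_*)$, (3.2) provides spaces $W_\alpha$ of dimension at most $m_0$ with
$$
T(z_\alpha)B\subset W_\alpha+Ce^{-\gamma k}B.
$$
Let $V'$ be the span of all the vectors $F(z_\alpha)$ and all the spaces $W_\alpha$ belonging to this subcube. Its dimension is at most $m':=r^m(1+m_0)$. By (3.6) and (3.7),
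$$
\operatorname{dist}(S^ky,V')\le C\varepsilon e^{-\gamma k}
$$
whenever $z$ lies in the subcube. There is one space $V'$ for each map $\phi$ and each subcube, hence at most $Ce^{\beta n}$ in all. $\square$

**Step 4: iteration**

Let $\eta>0$ and $a:=\eta/(2d)$. By (3.1), the set $A$ has a $(Ce^{\eta n/2},1,e^{-an})$-library, formed by the lines through the centers of the balls.

Fix an integer $J$ such that
$$
(2\log\Lambda+\gamma)/J<a, \tag{3.8}
$$
and put $\beta:=\eta/(2J)$ and $b:=a+\gamma$. Starting with $m_1:=1$, let $m_{j+1}$, $\varrho^{(j)}$ and $C_j$ be the numbers that Lemma 6 provides for $m=m_j$, for $j=1,\dots,J$. Put $\varrho:=\min_j\varrho^{(j)}$. None of these numbers depends on $n$ or $x$.

For $n\ge J$, write $n=k_1+\dots+k_J$ with $1\le k_j\le n/J+1$. Put $t_j:=k_1+\dots+k_j$, $t_0:=0$, and
$$
Z_j:=S^{t_j}(A\cap B_n(x,\varrho)),\qquad\varepsilon_j:=C_1\cdots C_j\,e^{-an-\gamma t_j}.
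$$
We have $\varepsilon_{j-1}\ge e^{-bn}$. By (3.8), we also have
$$
\varepsilon_{j-1}\le\varrho^{(j)}\Lambda^{-2k_j}e^{-\gamma k_j}
$$
for all $j$, once $n$ exceeds a threshold that does not depend on $x$. Thus (3.4) holds at every stage.

Since $Z_{j-1}\subset B_{k_j}(S^{t_{j-1}}x,\varrho)$, we may apply Lemma 6 to each space of the library for $Z_{j-1}$. By induction, $Z_j$ has a
$$
\big(Ce^{(\eta/2+j\beta)n},\ m_{j+1},\ \varepsilon_j\big)\text{-library}.
$$
For $j=J$ this is the assertion of Theorem 3, with $m=m_{J+1}$. The finitely many smaller values of $n$ are covered by increasing $C$, since $A$ is bounded. The proof is complete. $\square$

## 4. Application to dissipative PDEs

We take for $S$ the time-one map of an evolution equation, and for $A$ its global attractor or any other compact invariant set.

Our first example is the Navier–Stokes system with no-slip conditions on an arbitrary bounded open set $D\subset\mathbb R^2$,
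$$
u'+\nu\mathsf Au+\mathsf B(u,u)=f,\qquad u(0)=u_0.
$$
Here $\mathsf H$ and $\mathsf V$ are the closures of the divergence-free test fields in $L^2$ and $H^1_0$, $\mathsf A$ is the Stokes operator, $\mathsf B$ is the convection term, $\nu>0$ and $f\in\mathsf V'$. For each $u_0\in X:=\mathsf H$ there is a unique solution in
$$
\mathsf W:=L^2(0,1;\mathsf V)\cap H^1(0,1;\mathsf V')\subset C([0,1];\mathsf H),
$$
and the equation has a compact global attractor $A$ [19].

By Ladyzhenskaya's inequality, $\mathsf B$ is a bounded bilinear map from $\mathsf W\times\mathsf W$ to $L^2(0,1;\mathsf V')$. The linearized problem
$$
w'+\nu\mathsf Aw+\mathsf B(u,w)+\mathsf B(w,u)=g,\qquad w(0)=w_0,
$$
has a unique solution in $\mathsf W$ for all $g\in L^2(0,1;\mathsf V')$ and $w_0\in\mathsf H$. This follows by the Galerkin method from the usual estimate
$$
\frac{d}{dt}\|w\|_{\mathsf H}^2+\nu\|w\|_{\mathsf V}^2\le C\|u\|_{\mathsf V}^2\|w\|_{\mathsf H}^2+C\|g\|_{\mathsf V'}^2.
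$$
The implicit function theorem then shows that $S:u_0\mapsto u(1)$ is $C^\infty$. Its derivative is $DS(u_0)w_0=w(1)$, where $w$ is the solution with $g=0$.

For $g=0$, Gronwall's inequality gives $\|w(1)\|_{\mathsf H}\le C\|w(t)\|_{\mathsf H}$ for all $t\in[0,1]$. Hence
$$
\|w(1)\|_{\mathsf H}\le C\|w\|_{L^2(0,1;\mathsf H)}.
$$
The embedding of $\mathsf W$ into $L^2(0,1;\mathsf H)$ is compact by the Aubin–Lions lemma, so $DS(u_0)$ is compact. Theorem 1 now gives
$$
\sup_{n\ge1}n^sd_n(A)_{\mathsf H}<\infty\quad\text{for every }s>0,
$$
with no smoothness assumption on $f$ or $D$.

By Theorem 2, the measures of maximal entropy for $S$ form a nonempty compact convex set. This set is preserved by the time-$t$ maps $S_t$, $0\le t\le1$. Indeed, factor maps do not increase entropy, and $S_{1-t}\circ S_t=S$ fixes every invariant measure. Averaging over $t$ produces a measure of maximal entropy that is invariant under the whole Navier–Stokes semiflow.

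For damped hyperbolic equations, $\gamma^*$ is finite. Theorem 2 still applies, but (1.1) does not give $\tau(A)=0$. The following criterion does. Its proof uses the dyadic expansion of [5], truncated by blocks as in [10].

**Theorem 7.** *Let $A\subset X$ be compact and let $S=L+R$ satisfy $S(A)=A$. Assume that*

*(i) $L$ is a bounded linear operator on $X$ with spectral radius less than $1$;*

*(ii) $Y$ is a Banach space continuously embedded in $X$, whose unit ball $B_Y$ satisfies $d_n(B_Y)_X=O(n^{-\sigma})$ for some $\sigma>0$;*

*(iii) $R$ is a $C^\infty$ mapping from a neighborhood of $A$ in $X$ into $Y$.*

*Then (H) holds and $\tau(A)=0$.*

**Proof.** The operator $DS^p(x)-L^p$ is compact, so (H) holds. By (3.1), we have $d_n(A)_X=O(n^{-s})$ with $s=1/d$. It therefore suffices to show that any such rate $s$ implies every rate less than $s+\sigma$.

Take near-best approximations from spaces of dimensions $2^k$ and form their successive differences. This gives spaces $V_k$ with $\dim V_k\le2^{k+1}$ such that every element of $A-A$ has an expansion
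$$
\sum_{k\ge0}g_k,\qquad g_k\in V_k,\quad\|g_k\|\le C2^{-sk}. \tag{4.1}
$$

Fix $\eta>0$ and an integer $r\ge1/\eta$. For a large integer $K$, put $\varepsilon:=2^{-sK}$. By (3.1), $A$ is covered by at most $C\varepsilon^{-d\eta}$ balls of radius $\varepsilon^\eta$ centered in $A$. On a ball with center $a$, the Taylor polynomial of $R$ of degree $r$ approximates $R(y)$ within $C\varepsilon$ in $Y$.

Insert the expansion (4.1) of $y-a$ into this polynomial. The resulting terms are multiples of
$$
D^jR(a)(g_{k_1},\dots,g_{k_j}),\qquad j\le r.
$$
Those with $k_1+\dots+k_j\le K$ lie in a space of dimension at most $CK^r2^K$, which does not depend on $y$. The $Y$-norms of the others sum to at most
$$
C\sum_{l>K}(l+1)^r2^{-sl}\le CK^r2^{-sK}.
$$
Adding these spaces over all the balls, we approximate $R(A)$ in $Y$ within $CK^r2^{-sK}$ by a space of dimension at most $CK^r2^{(1+sd\eta)K}$. Since $\eta$ is arbitrary, $d_n(R(A))_Y=O(n^{-t})$ for every $t<s$.

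Approximating the error once more, now in $X$, gives
$$
d_{2n}(R(A))_X\le d_n(R(A))_Y\,d_n(B_Y)_X=O(n^{-t-\sigma}).
$$

Finally, every $y\in A$ has a backward orbit $(y_{-i})$ in $A$, and
$$
y=\sum_{i=0}^{I-1}L^iR(y_{-i-1})+L^Iy_{-I}.
$$
By (i), $\|L^i\|\le C\theta^i$ for some $\theta<1$. Consequently,
$$
d_{In}(A)_X\le Cd_n(R(A))_X+C\theta^I.
$$
The choice $I=\lceil(\log n)^2\rceil$ yields every rate less than $s+\sigma$. $\square$

As an example, consider the damped wave equation
$$
u_{tt}+\alpha u_t-\Delta u+u^3=f
$$
with Dirichlet conditions on a smooth bounded domain $D\subset\mathbb R^2$, where $\alpha>0$ and $f\in L^2(D)$. It has a compact global attractor in $X=H^1_0\times L^2$ [23]. Let $\mathcal H^s$ be the domain of $(-\Delta)^{s/2}$ and put $Y:=\mathcal H^{5/4}\times\mathcal H^{1/4}$. Weyl's law gives (ii) with $\sigma=1/8$.

The semigroup $L_t$ of the linear damped equation is strongly continuous on $X$ and on $Y$, and it decays exponentially on $X$. Thus (i) holds for $L=L_1$. By Duhamel's formula, $S=L+R$ with
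$$
R(u_0,u_1)=\int_0^1L_{1-t}\big(0,f-u(t)^3\big)\,dt.
$$
The contribution of $f$ is a fixed element of the domain of the generator, and so belongs to $Y$. The product of three functions is a bounded trilinear map from $H^1_0$ into $W^{1,3/2}\subset\mathcal H^{1/4}$. The solution $u\in C([0,1];H^1_0)$ is a $C^\infty$ function of the initial data, by the implicit function theorem, because the linearized Volterra equation is uniquely solvable. Hence (iii) holds.

By Theorems 7 and 2, this attractor has thickness exponent zero and carries a measure of maximal entropy.
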